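\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\opt}{\textsc{Opt}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\pend}{pend}
\DeclareMathOperator{\price}{price}

\title{Discounted Graph Search Below 3.59:\\ Minimum Latency, Expanding Search, and Norm Objectives}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In discounted graph search, a walk from a root pays the full cost of an edge once and an $\alpha$-fraction of it on every later use. The objective is the $p$-norm of the times at which the vertices are first reached. For $p=1$, Griesbach, Hommelsheim, and Klimm obtained approximation ratios that range from $2\mathrm{e}\approx5.44$ at $\alpha=0$ to $\gamma^*\approx3.591$ at $\alpha=1$. We obtain a ratio below $\gamma^*$ for every $\alpha\in[0,1]$.

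For $\alpha=1$, we give a $3.5$-approximation for the minimum latency (traveling repairperson) problem in general metrics. This improves the bound of Chaudhuri, Godfrey, Rao, and Talwar from 2003. For $\alpha=0$, we give a $3.04$-approximation for expanding search. We also improve the ratio for every $p>1$ and every $\alpha$. For $p=2$, which includes the traveling firefighter problem, the new ratio is $4.26$. All algorithms are deterministic and run in polynomial time.
\end{abstract}

\section{Introduction}

A searcher starts at a vertex $s$ of an undirected graph with non-negative edge costs and has to reach all other vertices. The \emph{latency} of a vertex is the cost spent before it is first reached. Two classical problems ask for the smallest sum of latencies. They differ in what the searcher pays for an edge that it has used before.

In \emph{pathwise search}, better known as the \emph{minimum latency} or \emph{traveling repairperson problem}, it pays the full cost again. Chaudhuri et al.~\cite{CGRT} gave a $\gamma^*$-approximation in 2003, where $\gamma^*\approx3.5911$ solves $\gamma\ln\gamma=\gamma+1$. To our knowledge, this ratio has not been improved for general graphs. In \emph{expanding search}, used edges are free, and the best known ratio is $2\mathrm{e}\approx5.44$ (Griesbach et al.~\cite{GHKS}).

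Griesbach, Hommelsheim, and Klimm~\cite{GHK} introduced a common generalization, the \emph{discounted graph search problem}. Repeated traversals are charged a fraction $\alpha\in[0,1]$ of the edge cost, and one minimizes the $p$-norm of the resulting \emph{$\alpha$-latencies}. For $p=1$, they prove the ratio
\[
\min_{\gamma>1}\frac{2(\gamma+\alpha)}{(1+\alpha)\ln\gamma},
\]
which decreases from $2\mathrm{e}$ to $\gamma^*$ as $\alpha$ goes from $0$ to $1$. For general $p$, they prove the ratio
\begin{equation}\label{eq:old}
\min_{\gamma>1}\frac{2(1+\alpha)}{\gamma-1}\left[\frac{\gamma^{2p}-\gamma^p}{p\ln\gamma}\right]^{1/p}
\end{equation}
with an algorithm that is either randomized or pseudo-polynomial.

\subsection{Our Results}

Our main result gives, for every discount factor, a ratio smaller than the one previously known for any discount factor.

\begin{theorem}\label{thm:one}
For $p=1$ and every fixed $\alpha\in[0,1]$, the discounted graph search problem has a deterministic polynomial-time algorithm with approximation ratio
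\[
\begin{cases}
3.04 & \text{if }\alpha=0,\\
\gamma^*-\frac14\min\{\alpha,\frac14\} & \text{if }0<\alpha<\frac12,\\
3.5 & \text{if }\frac12\le\alpha\le1.
\end{cases}
\]
\end{theorem}

The known algorithms concatenate rounds of geometrically growing cost, each of which imitates a \emph{prefix} of an optimal walk. We first show that such a round costs essentially twice as much as the prefix and reaches each of its vertices halfway through on average, whatever the value of $\alpha$. This already gives $\gamma^*+\eps$ for all $\alpha$. To go below $\gamma^*$, we avoid paying for the beginning of the optimal walk in every round.

For $\alpha>0$, we let up to one third of the rounds omit this beginning. The rounds are sampled independently from the solution of a linear program. A shortened round does harm only to vertices that the program visits partly early and partly late. These vertices also have several independent chances of being covered by the preceding rounds, and the two effects nearly cancel. For $\alpha=0$, we instead contract the vertices found so far, which makes the next round cheaper.

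The same rounds give a bound for all norms that does not depend on $\alpha$.

\begin{theorem}\label{thm:p}
For every fixed $p\ge1$, $\alpha\in[0,1]$, and $\eps>0$, the discounted graph search problem has a deterministic polynomial-time $(\varrho_p+\eps)$-approximation algorithm, where
\[
\varrho_p=\min_{\gamma>1}\frac{2}{\gamma-1}\left[\frac{\gamma^{2p}-1}{2p\ln\gamma}\right]^{1/p}<8.
\]
\end{theorem}

For each $\gamma$, this expression is $\frac1{1+\alpha}\bigl(\frac{1+\gamma^{-p}}2\bigr)^{1/p}<1$ times the one in~\eqref{eq:old}. Some values are listed below.

\begin{center}
\begin{tabular}{lcccc}
problem & $\alpha$ & $p$ & previous ratio & this work\\\hline
minimum latency & $1$ & $1$ & $3.59$ \cite{CGRT} & $3.5$\\
 & $1/2$ & $1$ & $4.24$ \cite{GHK} & $3.5$\\
expanding search & $0$ & $1$ & $5.44$ \cite{GHKS} & $3.04$\\
traveling firefighter & $1$ & $2$ & $11.28$ \cite{GHK}; $5.65$ claimed in \cite{FTT} & $4.26$
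\end{tabular}
\end{center}

\subsection{Related Work}

Blum et al.~\cite{Blum94} gave the first constant ratio for minimum latency. The constant $\gamma^*$ comes from the concatenation analysis of Goemans and Kleinberg~\cite{GK}. Archer et al.~\cite{ALW} showed that trees on a lower convex envelope suffice for that analysis, an argument that we adapt in Lemma~\ref{lem:sequence}. Better ratios are known for special metrics~\cite{AB,Sitters}. Our restriction to a constant number of scales at a time is inspired by the approximation schemes of Sitters~\cite{Sitters}. Time-indexed configuration programs for latency problems, solved by approximate separation and rounded by sampling, are due to Chakrabarty and Swamy~\cite{CS} and Post and Swamy~\cite{PS}. What we add are the shortened rounds and their analysis.

For expanding search, the ratio $2\mathrm{e}$ improved the ratio $8$ of Hermans et al.~\cite{HLM}. Our algorithm draws on two earlier ideas. Karpinski et al.~\cite{KMOZ} save cost by contracting earlier trees in the quality of service multicast tree problem, where the terminals of each level are given. Alpern and Lidbetter~\cite{AL} showed that a $2$-edge-connected network has an expanding search that can also be run backward.

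Norm objectives with $\alpha=1$ were studied by Golovin et al.~\cite{GGKT} and Farhadi et al.~\cite{FTT}. As observed in~\cite{GHK}, the latter work needs, for every $k$, a $k$-vertex tree that is no more expensive than the best $k$-vertex path. Theorem~\ref{thm:p} follows the geometric scheme of~\cite{FTT,GHK}, but needs such trees only up to a factor $1+\eps$. For $\alpha=1$, this approximate statement goes back to~\cite{CGRT} and the guessing technique of Arora and Karakostas~\cite{AK}. A monotonicity property associated with that technique is refuted in~\cite{GHK}, so we give a complete proof that does not use it. The proof compares tie-breaking rules at a threshold, as in work on Garg's $k$-MST algorithm~\cite{Garg,PR,BMWW}, and exchanges one edge at a time, as in~\cite{RG}.

\section{Preliminaries}

Let $G=(V,E)$ be connected with $|V|=n+1$. We call the $n$ vertices other than $s$ \emph{targets}. A walk $\pi$ that traverses each edge $e$ exactly $\nu_e$ times has \emph{$\alpha$-cost}
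\[
c_\alpha(\pi)=\sum_e c_e\,\varphi(\nu_e),\qquad\text{where }\varphi(0)=0\text{ and }\varphi(\nu)=1+\alpha(\nu-1)\text{ for }\nu\ge1.
\]
The function $\varphi$ is non-decreasing and subadditive, and $\varphi(\nu)\le\nu$. The latency of a vertex is the $\alpha$-cost of the shortest prefix that visits it. We fix an optimal walk $\pi^*$ and denote its value by $\opt$. Throughout, $\eta>0$ is a sufficiently small rational constant.

Let $M$ be the cost of a minimum spanning tree. We may assume $M>0$, and we have $M\le\opt\le2nM$ for every $p$. Delete all edges of cost above $2nM$, and scale the costs so that $M=\Gamma n^2$, where the large constant $\Gamma$ is chosen last. An additive error of $O(n+\log\Gamma)$ per target then amounts to at most $\eta\,\opt$, and we call it \emph{negligible}. Finally, subdivide every edge into polynomially many edges of cost at most $\eta^6$. The new vertices are not targets. This does not change the problem, because dropping the excursions that turn back inside an original edge increases no latency.

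An \emph{$x$--$y$ round of length $L$} that \emph{covers} a set $U$ of targets is a distribution over at most four $x$--$y$ walks, each visiting all of $U$, such that
\begin{itemize}
\item every $v\in U$ has expected latency at most $L$, and
\item the expected $\alpha$-cost is at most $2L$. If $x=y$, each of the walks has $\alpha$-cost at most $2L$.
\end{itemize}

\begin{proposition}\label{prop:concat}
Consider rounds of lengths $L_1,L_2,\dots$ that cover all targets, where the first starts in $s$ and each further round starts where the previous one ends. Let $j(v)$ be the first round covering $v$. One can compute a walk with total latency at most
\[
\sum_v\Bigl(L_{j(v)}+2\sum_{j<j(v)}L_j\Bigr)=\sum_v\Bigl(L_1+\sum_{j<j(v)}(L_j+L_{j+1})\Bigr).
\]
\end{proposition}
\begin{proof}
By subadditivity, a walk of round $j$ contributes at most its own latency for each $v$ with $j(v)=j$, and at most its $\alpha$-cost for each $v$ with $j(v)>j$. In every round, take the walk for which the sum of these contributions is smallest.
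\end{proof}

If $\xi$ is uniform in $[0,1)$, $a>0$, $\theta>1$, and $t_i=a\theta^{i+\xi}$ for $i=0,1,\dots$, then for all $C\ge0$,
\begin{equation}\label{eq:offset}
\E\Bigl[\sum_{i:\,t_i<C}t_i\Bigr]=\int_0^\infty a\theta^x\,\mathbf 1[a\theta^x<C]\,\mathrm dx\le\frac{C}{\ln\theta}.
\end{equation}

\section{Algorithms for the $1$-Norm of $\alpha$-Latencies}

Section~\ref{sec:rounds} states how rounds are found. Sections~\ref{sec:lp} and~\ref{sec:rounding} prove Theorem~\ref{thm:one} for $\alpha>0$, and Section~\ref{sec:zero} proves it for $\alpha=0$.

\subsection{Finding Good Rounds}\label{sec:rounds}

For a connected subgraph $H$ and a vertex set $A$ that meets it, let $\pend(H,A)$ be the set of bridges of $H$ that have no vertex of $A$ on one of their sides. Define
\[
\price(H,A)=c(H)+\alpha\,c(\pend(H,A)).
\]
A bridge that a walk traverses exactly once separates the ends of that walk. This gives the following fact.

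\begin{proposition}\label{prop:price}
If a walk in $H$ with both ends in $A$ traverses $e$ exactly $\nu\ge1$ times, then $e$ contributes at most $\varphi(\nu)c_e$ to $\price(H,A)$.
\end{proposition}

The proofs of the next two lemmas are deferred to Appendix~\ref{app}.

\begin{lemma}\label{lem:round}
Let vertices $x,y$, a number $\ell\ge1$, and rational weights $w\ge0$ on the targets be given. Call a connected subgraph $H$ \emph{admissible} if $\price(H,A)\le\ell$ for some $A\subseteq V(H)$ with $x,y\in A$ and $|A|\le4$. If an admissible subgraph exists, one can compute in polynomial time an $x$--$y$ round of length $(1+O(\eta))\ell$ that covers at least as much weight as any admissible subgraph contains.
\end{lemma}

\begin{lemma}\label{lem:contract}
Let $\alpha=0$, and let a vertex set $S\ni s$, an integer $k$, and $\ell\ge1$ be given. Suppose that some tree $H\ni s$ with $c(H)\le\ell$ has at least $k$ targets outside $S$. Let $\tau$ be the minimum cost of a tree in $G$ containing $S\cap V(H)$. Without knowing $H$, one can compute in polynomial time an $s$--$s$ round in the contracted graph $G/S$ that covers $k$ targets outside $S$ and has length at most $c(H)-\tau/2+O(\eta)\ell$.
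\end{lemma}

\subsection{A Linear Program with Short Rounds}\label{sec:lp}

Fix a rational $\gamma>1$, a large integer $m$, and $0<\delta\le\min\{\alpha,1/3\}$. Set
\[
\mu=1-\frac{\delta}{\gamma^2},\qquad
\kappa=\frac{\delta\,(\gamma+\gamma^2-\alpha/\gamma)}{\mu(1+\gamma)}.
\]
Let $b=\gamma^{m\xi}$ with $\xi$ uniform in $[0,1)$. We group the times $b,b\gamma,b\gamma^2,\dots$ into \emph{windows} of $m$ consecutive times and perform one round per time. When the next window would begin at a time of at least $M$, we finish with a single round of length $M$, namely a doubled minimum spanning tree traversed in a random direction. There are $O(\log n+\log\Gamma)$ rounds, so an additive constant in the length of each is negligible.

Each window starts and ends in $s$ and is treated separately. Denote its times by $t_1,\dots,t_m$, and let $J=\{3,\dots,m-1\}$ be the positions at which a round may be shortened. Let $\pi_j$ be the longest prefix of $\pi^*$ with $\alpha$-cost at most $t_j$. Let $v_j$ be its last vertex, with $v_{-1}=v_0=s$, and let $H_j$ be the subgraph it traverses. For $j\in J$, let $H'_j$ be the subgraph traversed by the part of $\pi_j$ after $\pi_{j-2}$. Define
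\begin{align*}
\ell_j&=1+\lfloor\price(H_j,\{s,v_{j-2},v_{j-1},v_j\})\rfloor,&
\ell'_j&=1+\lfloor\price(H'_j,\{v_{j-2},v_{j-1},v_j\})\rfloor.
\end{align*}

\begin{lemma}\label{lem:lengths}
We have $\ell_j\le t_j+2$ for all $j$. For $j\in J$, we also have
\[
\ell'_j\le t_j-\alpha t_{j-2}+2\qquad\text{and}\qquad(1-\delta)\ell_j+\delta\ell'_j\le\mu t_j+2.
\]
\end{lemma}
\begin{proof}
The first bound is Proposition~\ref{prop:price}. Let $j\in J$, and consider an edge that $\pi_j$ traverses $\nu_1$ times within $\pi_{j-2}$ and $\nu_2$ times afterward. Per unit of cost, it contributes at most
\[
\varphi(\nu_2)\le\varphi(\nu_1+\nu_2)-\alpha\varphi(\nu_1)
\]
to the price of $H'_j$. To the price of $H_j$ it contributes at most $\varphi(\nu_2)$ if $\nu_1=0$, and at most $\varphi(\nu_1)$ otherwise. In the second case, $\delta\le\alpha$ gives
\[
(1-\delta)\varphi(\nu_1)+\delta\varphi(\nu_2)\le(1-\delta)\varphi(\nu_1)+\alpha\nu_2=\varphi(\nu_1+\nu_2)-\delta\varphi(\nu_1).
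\]
The right-hand side bounds the weighted contribution in the first case as well.

After summing over the edges, it remains to check that $c_\alpha(\pi_j)-\beta c_\alpha(\pi_{j-2})\le t_j-\beta t_{j-2}+1$ for $\beta\in\{\alpha,\delta\}$. This holds because either $c_\alpha(\pi_{j-2})\ge t_{j-2}-1$ or $\pi_{j-2}=\pi_j=\pi^*$.
\end{proof}

The algorithm enumerates all vertices $q_1,\dots,q_{m-1}$ and all positive integers $\ell_j,\ell'_j$ that satisfy the inequalities of Lemma~\ref{lem:lengths}. These are polynomially many guesses. In the \emph{correct} guess, $q_j=v_j$ and the integers are those defined above. Set $q_0=q_m=s$. A \emph{full round} at position $j$ is a $q_{j-1}$--$q_j$ round of length $(1+O(\eta))\ell_j$, with the factor from Lemma~\ref{lem:round}. A \emph{short round} at position $j\in J$ is defined in the same way with $\ell'_j$.

The following program has a variable $x_{j,R}$ for each full round and a variable $x'_{j,R}$ for each short round, where rounds covering the same set are identified. The variable $Y_{v,j}$ is the extent to which target $v$ is still unvisited at time $t_j$. Let $\omega_j=\mu(1+\gamma)t_j$ for $3\le j\le m-2$, and $\omega_j=(1+\gamma)t_j$ for the other four positions.
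\begin{equation}\label{lp}\tag{LP}
\begin{aligned}
\text{minimize}\quad&\sum_{j=1}^m\omega_j\sum_vY_{v,j}\\
\text{subject to}\quad
&\sum_Rx_{j,R}=1,\quad\sum_{R\text{ covers }v}x_{j,R}\ge1-Y_{v,j}&&\text{for all }v\text{ and }1\le j\le m,\\
&\sum_Rx'_{j,R}=1,\quad\sum_{R\text{ covers }v}x'_{j,R}\ge Y_{v,j-2}-Y_{v,j}&&\text{for all }v\text{ and }j\in J,\\
&1\ge Y_{v,1}\ge\dots\ge Y_{v,m}\ge0&&\text{for all }v,\\
&x,x'\ge0.
\end{aligned}
\end{equation}
Let $n^*(t)$ be the number of targets whose latency in $\pi^*$ exceeds $t$.

\begin{lemma}\label{lem:lp}
For the correct guess, one can compute in polynomial time a feasible solution of~\eqref{lp} with value at most $1+\sum_j\omega_jn^*(t_j)$.
\end{lemma}
\begin{proof}
Consider the \emph{ideal} program, in which the full rounds at position $j$ are replaced by one column covering the targets of $H_j$, and the short rounds by one column covering those of $H'_j$. Setting $Y_{v,j}=1$ if $\pi_j$ misses $v$, and $Y_{v,j}=0$ otherwise, gives a solution of value $D^*=\sum_j\omega_jn^*(t_j)$.

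The dual of~\eqref{lp} has polynomially many variables. For each position and each of the two types of rounds, it has multipliers $w_v\ge0$ and $\beta$, and it requires every such round to cover $w$-weight at most $\beta$. It has polynomially many other constraints. Guess the polynomially bounded integer $D=\lfloor D^*\rfloor+1$ and add the constraint that the dual objective is at least $D$. Run the ellipsoid method, testing from each exponential family only the round that Lemma~\ref{lem:round} returns for the current $w$.

The subgraphs $H_j$ and $H'_j$ are admissible. So a point passing all tests would be feasible for the dual of the ideal program with value above $D^*$, which contradicts weak duality. The method therefore proves infeasibility using polynomially many rounds. Restrict~\eqref{lp} to these rounds. Its dual is feasible, since the zero vector is a solution, and has optimum below $D$. Hence the restricted program has a solution of value below $D$.
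\end{proof}

In every window, we keep the cheapest feasible solution found over all guesses.

\subsection{Rounding the Linear Program}\label{sec:rounding}

We first draw a \emph{pattern}. Each residue modulo $3$ is selected with probability $\delta$, and with probability $1-3\delta$ none is. The positions in $J$ with the selected residue are short, and all others are full. Thus the two positions before a short position and the one after it are full. We then draw the rounds independently, from $x_{j,\cdot}$ at full positions and from $x'_{j,\cdot}$ at short positions.

Fix a window and a target $v$, and write $Y_j=Y_{v,j}$ and $Y_0=1$. Given the pattern, let $u_j$ be the probability that rounds $1,\dots,j$ of this window all miss $v$.

\begin{lemma}\label{lem:miss}
For $1\le j\le m$,
\[
u_j\le Y_j\max\{Y_{j-1},\tfrac12\}+\mathbf 1[j\text{ is short}]\cdot Y_{j-1}Y_{j-2}(1-Y_{j-2}).
\]
\end{lemma}
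\begin{proof}
If $j$ is full, then $u_j\le u_{j-1}Y_j$. If $j$ is short, then
\[
u_j\le u_{j-1}Y_j+u_{j-1}(1-Y_{j-2})\qquad\text{and}\qquad u_{j-1}\le Y_{j-1}Y_{j-2}.
\]
So it suffices to show that $u_j\le y$ for $y=\max\{Y_j,\frac12\}$ and all $j\ge0$. This is clear unless $j$ is short. In that case, let $a=Y_{j-2}$. Since $a^2\le(1+a)/2\le(1+a)y$, we obtain
\[
u_j\le a^2y+a^2(1-a)\le a^2y+(1-a^2)y=y.\qedhere
\]
\end{proof}

Let $L_j=\ell_j$ at full positions and $L_j=\ell'_j$ at short positions. Let $L_{m+1}\le\gamma t_m+2$ be the corresponding value for the round after the window. Define
\[
\psi=\max_{1/2\le y\le1}\bigl(y+\kappa y(1-y)\bigr)=
\begin{cases}1&\text{if }\kappa\le1,\\(1+\kappa)^2/(4\kappa)&\text{if }\kappa>1.\end{cases}
\]

\begin{lemma}\label{lem:window}
We have $\E\bigl[\sum_{j=1}^m(L_j+L_{j+1})u_j\bigr]\le\psi\sum_{j=1}^m\omega_jY_j+O(m)$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:lengths}, $\E[L_j+L_{j+1}]\le\omega_j+4$. A position $j+1\in J$ is short with probability $\delta$, and then $j+2$ is full. Therefore,
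\[
\E\bigl[(L_{j+1}+L_{j+2})\,\mathbf 1[j+1\text{ is short}]\bigr]\le\delta(\gamma+\gamma^2-\alpha/\gamma)t_j+4\le\kappa\omega_j+4.
\]
Apply Lemma~\ref{lem:miss}, and group its second term for position $j+1$ with its first term for position $j$. Up to $O(m)$, the expectation is at most
\[
\sum_{j=1}^m\omega_jY_j\Bigl(\max\{Y_{j-1},\tfrac12\}+\kappa Y_{j-1}(1-Y_{j-1})\Bigr).
\]
The term in parentheses increases with $Y_{j-1}$ on $[0,\frac12]$, so it is at most $\psi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:one} for $\alpha>0$]
The very first round has length $O(\gamma^m)$, which is negligible. By Proposition~\ref{prop:concat} and Lemmas~\ref{lem:lp} and~\ref{lem:window}, the expected total latency for fixed $b$ is, up to negligible terms, at most
\begin{equation}\label{eq:total}
(1+O(\eta))\,\psi\sum_{\text{windows}}\ \sum_{j=1}^m\omega_j\,n^*(t_j).
\end{equation}
Apply~\eqref{eq:offset} with $\theta=\gamma^m$ to each position $j$ and to the latency $C$ of each target in $\pi^*$. It shows that the expectation of~\eqref{eq:total} over $b$ is at most
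\[
(1+O(\eta))\,\psi\,\Bigl(\mu+\frac4m\Bigr)\frac{1+\gamma}{\ln\gamma}\,\opt.
\]

Rounding $b$ up to a power of $1+\eta$ increases~\eqref{eq:total} by a factor of at most $1+\eta$. So it suffices to try constantly many values of $b$, together with the four patterns. The expectation of the bound in Proposition~\ref{prop:concat} is then an explicit sum of products, and the rounds can be fixed one by one using conditional expectations. For small $\eta$ and large $m$, we obtain a deterministic algorithm whose ratio is arbitrarily close to
\[
\psi\,\mu\,\frac{1+\gamma}{\ln\gamma}.
\]

For $\alpha\ge\frac12$, take $\gamma=3.2$ and $\delta=\frac13$. Then $\mu(1+\gamma)/\ln\gamma<3.4934$ and $\kappa<1.0898$. Hence $\psi<1.00186$, and the product is below $3.4999$.

For $0<\alpha<\frac12$, take $\delta=\min\{\alpha,\frac14\}$ and let $\gamma$ approach $\gamma^*$. Then $\kappa\le\delta\gamma/\mu<1$, so $\psi=1$. The ratio approaches $\gamma^*-\delta/\gamma^*<\gamma^*-\delta/4$.
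\end{proof}

\subsection{Expanding Search}\label{sec:zero}

Let $\alpha=0$. Moving between visited vertices is free. So if the vertices of $S$ have been visited, a round in $G/S$ can be carried out in $G$ at no extra cost. A round of length $L$ that raises the number of covered targets from $x$ to $x'$ contributes $2L\bigl(n-\frac{x+x'}2\bigr)$ to the bound of Proposition~\ref{prop:concat}.

The algorithm is a dynamic program. For each $x\in\{0,\dots,n\}$, it stores one sequence of rounds that covers exactly $x$ targets, namely the one with the smallest total contribution found so far. The entry for $x=0$ is the empty sequence. The entries are processed by increasing $x$. Let $S$ consist of $s$ and the targets covered by entry $x$. For every $1\le k\le n-x$ and every power of two $\ell\in[1,2M]$, we apply Lemma~\ref{lem:contract} and use the resulting round to update entry $x+k$. The output is obtained from entry $n$.

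For the analysis, let $f(k)$ be the minimum cost of a tree that contains $s$ and at least $k$ targets. Let $g\colon[0,n]\to\mathbb R$ be the lower convex envelope of $f$. It is non-decreasing, agrees with $f$ at its breakpoints (which include $0$ and $n$), and satisfies $\int_0^ng\le\sum_kf(k)\le\opt$. For a sequence $0=k_0\le k_1\le\dots\le k_l=n$, define
\[
c_j=g(k_j),\qquad a_j=2c_j-c_{j-1},\qquad h_j=n-\frac{k_{j-1}+k_j}2,\qquad\Phi=\sum_{j=1}^la_jh_j.
\]

\begin{lemma}\label{lem:sequence}
Some strictly increasing sequence of breakpoints satisfies $\Phi\le\frac{10}{3\ln3}\opt+O(n)$.
\end{lemma}
\begin{proof}
With $h_{l+1}=0$, we have $\Phi=\sum_jc_j(2h_j-h_{j+1})$, and the coefficients $2h_j-h_{j+1}$ are non-negative. For $j\ge1$, let $t_j=3^{j-1+\xi}$ and $k_j=\max\{x\in[0,n]:g(x)\le t_j\}$, stopping when $k_j=n$. Then
\[
\Phi\le\sum_jt_j(2h_j-h_{j+1})=\frac53\sum_jt_jh_j+O(n)=\frac{10}3\sum_jt_j(n-k_j)+O(n).
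\]
Since $n-k_j$ is the measure of $\{x:g(x)>t_j\}$, inequality~\eqref{eq:offset} gives the desired bound for some $\xi$.

It remains to move the entries to breakpoints. Deleting a repeated entry removes one non-negative term from $\sum_ja_jh_j$ and leaves the others unchanged. Now suppose that $k_j$ is not a breakpoint. On its linear piece of $g$, the function $\Phi$ is concave in $k_j$, because $c_j$ has non-negative slope and $2h_j-h_{j+1}$ has slope $-\frac12$. So $k_j$ can be moved to a breakpoint or to a neighboring entry without increasing $\Phi$. Repeating these steps proves the lemma.
\end{proof}

\begin{lemma}\label{lem:dp}
For this sequence, entry $n$ has total contribution at most $(1+O(\eta))\Phi+O(n^2)$.
\end{lemma}
\begin{proof}
Let $H_j$ be a tree of cost $c_j$ containing $s$ and exactly $k_j$ targets. We follow entries $0=x_0\le x_1\le\dots\le x_l=n$ of the table. Suppose that entry $x_{j-1}$ covers $i_j$ targets of $H_j$, and set $x_j=x_{j-1}+k_j-i_j$. The surplus $d_j=x_j-k_j$ is non-negative, and $d_0=d_l=0$.

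Let $\lambda_j$ be the right slope of $g$ at $k_j$. For $H=H_j$, the value $\tau$ in Lemma~\ref{lem:contract} satisfies
\[
\tau\ge g(i_j)\ge c_{j-1}+\lambda_{j-1}(i_j-k_{j-1})=c_{j-1}-\lambda_{j-1}(d_j-d_{j-1}).
\]
So the algorithm considers a round from entry $x_{j-1}$ to entry $x_j$ whose length $L_j$ satisfies
\[
2L_j\le a_j+\lambda_{j-1}(d_j-d_{j-1})+O(\eta)(c_j+1).
\]
If $x_j=x_{j-1}$, this holds with $L_j=0$. Entry $n$ thus has total contribution at most $\sum_j2L_jh'_j$, where $h'_j=n-\frac{x_{j-1}+x_j}2\le h_j$. As $c_j\le a_j$ and $l\le n$, the error terms sum to $O(\eta)\Phi+O(n^2)$.

For the first of the two main terms, we have
\[
\sum_{j=1}^la_jh'_j=\Phi-\frac12\sum_{j=1}^{l-1}d_j(a_j+a_{j+1}).
\]
For the second, summation by parts and $\lambda_{j-1}\le\lambda_j$ give
\begin{align*}
\sum_{j=1}^l\lambda_{j-1}(d_j-d_{j-1})h'_j
&\le\sum_{j=1}^{l-1}d_j\lambda_{j-1}(h'_j-h'_{j+1})\\
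&=\frac12\sum_{j=1}^{l-1}d_j\lambda_{j-1}(k_{j+1}-k_{j-1})+\frac12\sum_{j=1}^{l-1}d_jd_{j+1}(\lambda_{j-1}-\lambda_j)\\
&\le\frac12\sum_{j=1}^{l-1}d_j(c_{j+1}-c_{j-1}),
\end{align*}
where the last step uses convexity. Since $c_{j+1}-c_{j-1}\le a_j+a_{j+1}$, the two main terms add up to at most $\Phi$.
\end{proof}

As $10/(3\ln3)<3.035$, Lemmas~\ref{lem:sequence} and~\ref{lem:dp} prove Theorem~\ref{thm:one} for $\alpha=0$.

\section{Algorithms for the $p$-Norm of $\alpha$-Latencies}

Lemma~\ref{lem:round} provides a round for every length bound, and it bounds the cost of every walk of a closed round. The interpolated (``phantom'') trees of~\cite{CGRT,GHK}, which rely on a linear objective, are therefore not needed.

\begin{proof}[Proof of Theorem~\ref{thm:p}]
Fix a rational $\gamma>1$ close to the minimizer. Let $t_j=\gamma^{j-1+\xi}$ for $j=1,2,\dots$, up to the first $t_j\ge2nM$. For each $j$, apply Lemma~\ref{lem:round} with $x=y=s$, $\ell=t_j$, and unit weights. By Proposition~\ref{prop:price}, round $j$ covers at least as many targets as $\pi^*$ visits by time $t_j$. We suppress the common factor $1+O(\eta)$.

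The rounds before round $j$ cost at most $a=2t_j/(\gamma-1)$, whichever walks are chosen. A target first covered in round $j$ has latency at most $a+X$, where $X\in[0,2t_j]$ and $\E[X]\le t_j$. By convexity,
\[
\E[(a+X)^p]\le\frac{a^p+(a+2t_j)^p}2=\Bigl(\frac{2t_j}{\gamma-1}\Bigr)^p\,\frac{1+\gamma^p}2.
\]
We choose the walk of round $j$ that minimizes the sum of $(a+X)^p$ over these targets.

Let $C_k$ be the maximum of $1$ and the $k$-th smallest target latency in $\pi^*$. Raising latencies to $1$ is negligible. Order the targets by the first round that covers them. The $k$-th target is covered no later than in the first round with $t_j\ge C_k$. This $t_j$ is distributed as $C_k\gamma^\xi$, so $\E[t_j^p]=C_k^p(\gamma^p-1)/(p\ln\gamma)$. Hence, for some $\xi$, the sum of the $p$-th powers of the latencies is at most
\[
\Bigl(\frac2{\gamma-1}\Bigr)^p\,\frac{\gamma^{2p}-1}{2p\ln\gamma}\sum_kC_k^p.
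\]
Rounding $\gamma^\xi$ up to a power of $1+\eta$ increases the first $t_j\ge C_k$ by a factor of at most $1+\eta$. So constantly many offsets suffice. Finally, $\gamma=2$ shows that $\varrho_p<8$.
\end{proof}

\section{Discussion}

The constant $\gamma^*$ is not a barrier for any discount factor, but we do not expect our ratios to be optimal. The natural goal is $2+\eps$ for all $\alpha$ and $p$, which would match the known ratio for $k$-MST~\cite{Garg}. We neither reach this bound nor rule it out.

Two more modest questions remain as well. Our guarantee jumps at $\alpha=0$, because the proof of Lemma~\ref{lem:contract} moves freely between visited vertices. A version of that lemma for small positive $\alpha$ could remove the jump. Also, our running times are polynomials of very high degree because of the guessing, and it would be useful to obtain the same ratios without it.

\appendix
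\section{Computation of Good Rounds}\label{app}

We allow \emph{virtual edges}. A virtual edge joins two vertices, costs their distance, and is traversed along a fixed shortest path. By subadditivity, replacing virtual edges by their paths increases no $\alpha$-cost.

To \emph{$\Delta$-split} a rooted tree $T$ whose edges cost at most $\Delta$, repeat the following step while the remaining tree costs at least $\Delta$. Take a lowest vertex whose subtree costs at least $\Delta$. Each of its branches costs less than $2\Delta$. Remove branches until their total cost reaches $\Delta$, and let them form a \emph{piece}. What remains at the end is a last piece. This partitions the edges into at most $1+c(T)/\Delta$ subtrees of cost at most $3\Delta$. All of them cost at least $\Delta$, except possibly the last, which contains the root. The \emph{top} of a piece is its vertex closest to the root.

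\subsection{Trees That Meet a Quota}

\begin{lemma}\label{lem:quota}
Consider a graph $(V,E)$ with edge costs at most $\zeta$, a root $r$ adjacent to all other vertices, and integer weights $w\ge0$ with $w(r)=0$. Let $Q$ and $\Delta\ge\zeta$ be given. Suppose that some $2$-edge-connected multigraph $Z\ni r$, formed from copies of edges in $E$, has weight $w(Z)\ge Q$. Without knowing $Z$, one can compute in polynomial time a tree containing $r$ with weight at least $Q$ and cost at most $(1+\zeta/\Delta)c(Z)+7\Delta$.
\end{lemma}

\begin{proof}
We use the growth phase of Goemans and Williamson~\cite{GW}, letting the component of the root grow as well (compare~\cite{JMP}). For a parameter $\lambda\ge0$, it maintains values $z_X\ge0$, initially zero, with
\begin{equation}\label{eq:dual}
\sum_{X:\,e\text{ leaves }X}z_X\le c_e\quad(e\in E),\qquad
\sum_{X\subseteq U}z_X\le\lambda w(U)\quad(U\subseteq V\setminus\{r\}).
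\end{equation}
An edge or set is \emph{tight} if its constraint holds with equality. Unions of tight sets are tight, because $U\mapsto\sum_{X\subseteq U}z_X$ is supermodular.

A \emph{run} starts with all singletons as active components. In each step, it raises $z_X$ for all active components $X$ by a common amount, possibly zero, subject to~\eqref{eq:dual}, and then performs one \emph{event}. An event either deactivates a tight active component, or selects a tight edge leaving an active component and merges the components of its ends into an active one. Ties are broken arbitrarily. The component of $r$ is always active. The run stops when one component is left, after $O(|V|)$ events. The sets with $z_X>0$ form a laminar family $\mathcal L$, so it suffices to enforce the set constraints for components.

\medskip\noindent\emph{Step 1: $z$ does not depend on tie-breaking.}
During growth by a positive amount, no tight edge leaves an active component. So each active component is a connected component of the graph of tight edges, and it contains $r$ or is not tight. Every other connected component of that graph is a union of inactive components and hence tight. The growing sets are thus determined by the current $z$. Therefore all runs for $\lambda$ end with the same $z$.

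Call a spanning tree \emph{compatible} if its edges are tight and it induces a connected subgraph on every $X\in\mathcal L$. Every run selects a compatible tree. A compatible tree consists of independent choices of a spanning tree for each $X\in\mathcal L\cup\{V\}$, with the maximal proper subsets of $X$ in $\mathcal L$ contracted. So any compatible tree can be turned into any other by at most $|V|$ single edge exchanges that preserve compatibility.

\medskip\noindent\emph{Step 2: Every compatible tree has a subtree $T\ni r$ with}
\begin{equation}\label{eq:gw}
c(T)+2\lambda w(V\setminus V(T))\le2\sum_{X\not\ni r}z_X.
\end{equation}
Let $T\ni r$ be an inclusion-minimal subtree for which $V\setminus V(T)$ is tight. Consider a moment of positive growth in some run, and let $U$ be a connected component of $T$ after deleting the active sets. We claim that at least two edges of $T$ leave $U$.

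Each $v\in U$ lies in an inactive component. Let $U_v\ni v$ be the maximal member of $\mathcal L$ inside that component, or $\{v\}$ if there is none. The component is tight and is partitioned by sets of this form, so $U_v$ is tight. By compatibility, $U_v\cap V(T)$ is connected in $T$ and hence contained in $U$. Therefore $(V\setminus V(T))\cup U$ is a union of tight sets and is tight. If only one edge of $T$ left $U$, then $T-U$ would contradict minimality. This proves the claim.

Suppose that $a$ active sets meet $T$, one of which contains $r$. Contracting them and all the sets $U$ turns $T$ into a tree. By the claim, the active sets have total degree at most $2(a-1)$ in it. Since the edges of $T$ are tight, summing over time gives
\[
c(T)\le2\sum_{X\not\ni r,\ X\cap V(T)\ne\emptyset}z_X.
\]
Tightness of $V\setminus V(T)$ now yields~\eqref{eq:gw}. A subtree satisfying~\eqref{eq:gw} can be found by minimizing the left-hand side with a dynamic program.

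Every set $X\not\ni r$ that meets $Z$ is left by at least two edges of $Z$. By~\eqref{eq:dual}, the right-hand side of~\eqref{eq:gw} is thus at most $c(Z)+2\lambda w(V\setminus V(Z))$. Hence~\eqref{eq:gw} implies
\begin{equation}\label{eq:lagrange}
c(T)\le c(Z)+2\lambda(w(T)-Q).
\end{equation}

\medskip\noindent\emph{Step 3: Two neighboring trees.}
For $\lambda=0$, the tree from Step~2 has cost zero, and we are done if its weight is at least $Q$. For $\lambda>c(E)$, it contains all vertices of positive weight, since $\sum_Xz_X\le c(E)$. By bisection, we maintain $\lambda^-<\lambda^+$, each with a run and a subtree from Step~2, such that $w(T^-)<Q\le w(T^+)$. This needs no monotonicity.

For a fixed sequence of events, the amounts of growth are affine functions of $\lambda$ with coefficients of polynomial encoding length. Hence the values of $\lambda$ for which this sequence is a run and a fixed subtree satisfies~\eqref{eq:gw} form a closed interval, whose finite endpoints are rationals of polynomial encoding length. After polynomially many bisection steps, $[\lambda^-,\lambda^+]$ contains at most one rational of that length. The intervals belonging to $T^-$ and $T^+$ then intersect, and we compute a common point $\lambda$.

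For this $\lambda$, transform the one compatible tree into the other by single exchanges, and apply Step~2 to each intermediate tree. We obtain trees $T_1,T_2$ that satisfy~\eqref{eq:lagrange} and $w(T_1)<Q\le w(T_2)$, and whose union has at most one cycle. Choose $\theta$ with $(1-\theta)w(T_1)+\theta w(T_2)=Q$. Then $(1-\theta)c(T_1)+\theta c(T_2)\le c(Z)$.

\medskip\noindent\emph{Step 4: Interpolation.}
Let $I$ and $E_0$ be the common vertices and the common edges of $T_1$ and $T_2$. Their union has at most as many edges as vertices, so $|E_0|\ge|I|-2$. Thus $E_0$ and at most one further edge to $r$ connect $I$.

The parent edges in $T_i$ of the vertices outside $I$ form a tree rooted at the contracted set $I$, of cost at most $c(T_i)-c(E_0)$. We $\Delta$-split both of these trees and credit each vertex to the piece containing its parent edge. No vertex is credited twice. Taking the pieces of $T_1$ to the extent $1-\theta$ and those of $T_2$ to the extent $\theta$ gives weight $Q-w(I)$ at cost at most $c(Z)-c(E_0)$. So taking whole pieces by increasing ratio of cost to weight reaches this weight at cost at most $c(Z)-c(E_0)+3\Delta$.

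A chosen piece whose top is not $I$ costs at least $\Delta$, and we join its top to $r$ at cost at most $\zeta$. The result is connected, has weight at least $Q$, and costs at most
\[
c(E_0)+\zeta+(1+\zeta/\Delta)\bigl(c(Z)-c(E_0)+3\Delta\bigr)\le(1+\zeta/\Delta)c(Z)+7\Delta.
\]
We return a spanning tree of it.
\end{proof}

\subsection{Guessing a Skeleton}

Let $H$ be connected with $c(H)\le\ell$, where $\ell\ge1$, and let $A\subseteq V(H)$ with $1\le|A|\le4$. Set $\zeta=\eta^3\ell$. Root a spanning tree of $H$ at a vertex of $A$ and $(\zeta/3)$-split it. Let $N$ consist of $A$ and the tops of the pieces, so that $|N|=O(\eta^{-3})$. Let $K$ be the minimal subtree containing $N$. Then:
\begin{itemize}
\item[(S1)] Every vertex of $H$ is within distance $\zeta$ of $N$.
\item[(S2)] A path in the spanning tree that starts in $K$ and uses no edge of $K$ lies in one piece, and so costs at most $\zeta$.
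\end{itemize}
Cut $K$ into $O(\eta^{-5})$ paths of cost at most $\eta^5\ell$, called \emph{segments}, such that the set $N'$ of their ends includes $N$ and all branching vertices of $K$. The \emph{link} of a segment is the virtual edge between its ends. The links form a tree on $N'$ of cost at most $c(K)$.

The algorithms below enumerate all polynomially many choices of $N$, $N'$, and the links. Their outputs can be checked directly, so it suffices to analyze the correct choice.

\begin{lemma}\label{lem:skeleton}
Let $S$ be a vertex set that is empty or meets $A$. Let $w\ge0$ be integer weights that vanish on $S$, and let $0\le Q\le w(H)$. One can compute in polynomial time a tree $T$ in $G/S$, possibly with virtual edges, that contains $N'$, has weight at least $Q$, and satisfies
\[
c(T)\le c(H)+c(\pend(H,S\cup N))+O(\eta)\ell.
\]
Its edges cost at most $\zeta$, and its vertices are within distance $\zeta$ of $S\cup N$.
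\end{lemma}
\begin{proof}
Keep only the vertices within distance $\zeta$ of $S\cup N$. By~(S1), they include $V(H)$. Give each of them a virtual edge to its nearest vertex of $S\cup N$, contract $S\cup N$ to a root of weight zero, and lower $Q$ by $w(N)$. For each remaining vertex of $N'$, add $w(V)+1$ both to its weight and to $Q$. This forces it into every tree that meets the quota.

After the contraction, $H$ with the edges of $\pend(H,S\cup N)$ doubled is $2$-edge-connected. Apply Lemma~\ref{lem:quota} with $\Delta=\eta^2\ell$. In $G/S$, the result is a forest that contains $N'$ and has at most $|N|$ components, each of which meets $N$. We connect them by at most $|N|$ links, which cost $O(\eta^2)\ell$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:round}}

Scale the weights to integers, and let $H$ be an admissible subgraph of maximum weight, with its set $A$. We construct a suitable round for every quota $Q\le w(H)$. Bisection on $Q$ then finds a successful quota of at least $w(H)$.

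Take $T$ from Lemma~\ref{lem:skeleton} with $S=\emptyset$, and let $\Lambda$ be the total cost of the links. No edge of $K$ belongs to $\pend(H,N)$, so $\Lambda\le c(H)-c(\pend(H,N))$. Since $\pend(H,N)\subseteq\pend(H,A)$,
\[
\Psi:=(1+\alpha)c(T)+(1-\alpha)\Lambda\le2\price(H,A)+O(\eta)\ell\le2\ell+O(\eta)\ell.
\]
It suffices to turn $T$ into a round of length $\Psi/2+O(\eta)\ell$. From now on, we omit terms $O(\eta)\ell$.

Root $T$ at $x$ and $(\eta\ell)$-split it. Let $W$ be the minimal subtree containing $x$, $y$, and all tops. It has $O(1/\eta)$ leaves, and hence $O(1/\eta)$ vertices of odd degree. The other edges form trees of depth at most $3\eta\ell$ that hang from $W$. Let $B$ be $1+\alpha$ times their total cost, so that
\[
\Psi=(1+\alpha)c(W)+(1-\alpha)\Lambda+B.
\]
We describe two pairs of walks.

\emph{First pair.} Let $P$ be the $x$--$y$ path of $T$. Let $\sigma$ be a depth-first $x$--$y$ walk that traverses $P$ once and all other edges of $T$ twice. Its partner follows $P$, then $\sigma$ backward, then $P$ again. Their average $\alpha$-cost is at most $(1+\alpha)c(W)+B$.

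Cut $\sigma$ at a visit to $v$. The two latencies of $v$ sum to at most $c(P)$ plus the $\alpha$-costs of the two parts. Each edge of $W$ is counted at most twice. A hanging edge has both traversals in the same part, unless it lies on the short path from $W$ to $v$. So the two latencies sum to at most $2c(W)+B$.

\emph{Second pair.} We correct parities as in Christofides' algorithm. Join each odd vertex of $W$ to its nearest vertex of $N$, at total cost $O(\zeta/\eta)$. The links form a tree on $N'$, so some subset of them makes all degrees even. Take an Euler tour from $x$ of the component containing $W$, and insert depth-first tours of the hanging trees. The two walks traverse this tour forward and backward, and then go from $x$ to $y$ along links. Each has $\alpha$-cost at most $c(W)+(1+\alpha)\Lambda+B$. Cutting the tour at $v$ shows that the two latencies of $v$ sum to at most $c(W)+\Lambda+B$.

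If $c(W)\le\Lambda$, we choose uniformly from the first pair. Its bounds on the cost and on twice the latency are both at most $\Psi$. Otherwise, we choose from the first pair with probability $\alpha$ and from the second with probability $1-\alpha$. Twice the expected latency is then at most
\[
2\alpha c(W)+(1-\alpha)(c(W)+\Lambda)+B=\Psi,
\]
and the expected cost is at most
\[
(1+\alpha^2)c(W)+(1-\alpha^2)\Lambda+B=\Psi-\alpha(1-\alpha)(c(W)-\Lambda)\le\Psi.
\]
Finally, let $x=y$. Then each walk of the first pair costs at most $(1+\alpha)c(W)+B\le\Psi$. Each walk of the second pair costs at most $c(W)+\Lambda+B$, which is at most $\Psi$ whenever that pair is used.\qed

\subsection{Proof of Lemma~\ref{lem:contract}}

Let $A=\{s\}$, let $r$ be the contracted set $S$, and let $C$ be the minimal subtree of $H$ containing $S\cap V(H)$. Apply Lemma~\ref{lem:skeleton} with $Q=k$ and unit weights on the targets outside $S$. No edge of $K\cup C$ belongs to $\pend(H,S\cup N)$, so the resulting tree $T$, rooted at $r$, satisfies
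\begin{equation}\label{eq:T}
c(T)\le2c(H)-c(K\cup C)+O(\eta)\ell.
\end{equation}
We augment $T$ until only small subtrees hang from bridges, and then search it in both directions.

\medskip\noindent\emph{Step 1: The augmentation.}
Viewed in $G$, the tree $T$ is a forest with one vertex of $S$ in each component. We $(\eta^2\ell)$-split each component of cost at least $\eta^2\ell$. The other components form, together with $r$, one \emph{root piece}. There are $O(\eta^{-2})$ pieces. Obtain $T^+$ by adding the following virtual edges, which cost $O(\eta)\ell$ in total:
\begin{enumerate}
\item[(i)] for any two pieces that are joined by a link, one such link;
\item[(ii)] for each piece with a vertex within distance $2\zeta$ of $S$, an edge from one such vertex to $r$;
\item[(iii)] for each top, an edge to its nearest vertex of $S\cup N$.
\end{enumerate}
Every bridge $e$ of $T^+$ is an edge of $T$. Let $X_e$ be the set of vertices below it, and call $e$ \emph{heavy} if $c(T[X_e])\ge\eta\ell$. Let $F$ be the set of heavy bridges that have no heavy bridge above them. The sets $X_e$ for $e\in F$ are disjoint, so $|F|=O(1/\eta)$.

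For $e\in F$, let $P_e$ be the piece containing $e$, and let $X'_e=X_e\setminus V(P_e)$. Since $P_e$ is not the root piece, it is connected in $G$. Moreover, $\sum_{e\in F}c(P_e)=O(\eta)\ell$. Every piece other than $P_e$ lies on one side of the bridge $e$, so~(i) and~(ii) imply:
\begin{enumerate}
\item[(a)] A link with one end in $X'_e$ has its other end in $X'_e\cup V(P_e)$.
\item[(b)] Every vertex of $X'_e$ has distance more than $2\zeta$ from $S$.
\end{enumerate}
Let $Y$ be the set of links with an end in some $X'_e$, $e\in F$. Obtain $D$ from $T^+$ by adding a new copy of every link in $Y$ and a second copy of every $P_e$, $e\in F$.

\medskip\noindent\emph{Step 2: The cost of $D$.}
Let $K_Y\subseteq K$ be the union of the segments whose links are in $Y$. By~(b), all vertices of $K_Y$ have distance more than $\zeta$ from $S$. Consider the path in $H$ between two vertices of $S\cap V(H)$. It cannot end at a vertex of $K_Y$, and by~(S2) it cannot leave $K$ there. So it uses only whole segments of $K_Y$. By~(a), these segments split into stretches each of which has both ends in the same piece $P_e$. We replace each stretch by a path in that piece.

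Hence $C\setminus K_Y$ and the pieces $P_e$ together connect $S\cap V(H)$ in $G$. This gives $\tau\le c(K\cup C)-c(K_Y)+O(\eta)\ell$. With~\eqref{eq:T}, we obtain
\[
c(D)\le c(T)+c(K_Y)+O(\eta)\ell\le2c(H)-\tau+O(\eta)\ell.
\]

\medskip\noindent\emph{Step 3: No bridge of $D$ is heavy.}
Suppose that a heavy bridge $e'$ of $T^+$ is still a bridge in $D$. It equals or lies below some $e\in F$. It is not in the doubled piece $P_e$, so $X_{e'}\subseteq X'_e$. If $X_{e'}$ contained a vertex of $N'$, the path of links from that vertex to $s$ would leave $X_{e'}$ through a link of $Y$. This is impossible, since $e'$ is a bridge. By~(iii), $X_{e'}$ therefore contains no top. So $T[X_{e'}]$ lies in the piece containing $e'$ and costs at most $3\eta^2\ell<\eta\ell$, a contradiction.

\medskip\noindent\emph{Step 4: The two walks.}
Let $D_0$ be the $2$-edge-connected component of $r$ in $D$, without loops. By Step~3, all other vertices lie in subtrees of $T$ of cost at most $2\eta\ell$ that hang from $D_0$.

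Following~\cite{AL}, we order the edges of $D_0$ so that every prefix and every suffix is connected and contains $r$. Take an ear decomposition that begins with a cycle through $r$, and list this cycle starting from $r$. For each further ear, name its ends $u,u'$ so that the current order reaches $u$ no later than $u'$. Insert the ear, directed from $u$ to $u'$, just after the first edge containing $u$, or at the beginning if $u=r$. If $u'\ne r$, then $u'$ lies on at least two listed edges, and the last of them comes after the ear. So both properties are preserved.

Insert each hanging tree as one block, just after the first edge of $D_0$ containing its attachment vertex, or at the beginning if that vertex is $r$. The list can now be searched both forward and backward, with each block explored from its attachment vertex. Since $\alpha=0$, both searches are closed walks of cost at most $c(D)$. For any vertex, the parts of the list that the two searches need to reach it overlap in at most one block. Its two latencies thus sum to at most $c(D)+2\eta\ell$. Choosing a direction uniformly at random gives a round of length
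\[
c(D)/2+\eta\ell\le c(H)-\tau/2+O(\eta)\ell,
\]
as claimed.\qed

\end{document}
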